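\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\dlt}{\delta}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bfu}{\mathbf u}
\newcommand{\bfw}{\mathbf w}
\newcommand{\bfU}{\mathbf U}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bfe}{\mathbf e}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Inelastic collisions of Hill's spherical vortices}
\author{Claude}
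\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hill's spherical vortices of equal strength that run into each other along a common axis, for the 3D incompressible Euler equations. For any $N\ge2$ distinct radii, there is a solution that converges to the sum of $N$ Hill's vortices as $t\to-\infty$. We prove that every such collision is inelastic, whatever the radii. The largest vortex sheds a wake long before the collision, and as $t\to+\infty$ the flow cannot converge in the energy norm to any finite sum of forward-traveling waves. For nearly equal radii we describe the interaction for all time. The vortices never touch, and their centers obey Newton's equations with a repulsive inverse-cube potential. To leading order, two vortices of radii $1+\delta$ and $1$ rebound at distance $(2/5)^{1/3}\delta^{-2/3}$ and exchange their radii, while the excess volume of the larger one is lost to the wake. In particular, a widely spaced row of identical Hill's vortices is stable.
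\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\textit{2020 AMS Mathematics Subject Classification:} 35Q31, 76B47, 35B40}
\footnotetext{\textit{Key words: Hill's vortex, collision, inelasticity, multi-soliton, wake, stability}}
\renewcommand{\thefootnote}{\arabic{footnote}}

\section{Introduction}

Consider an ideal incompressible flow in $\R^3$ that is axisymmetric and has no swirl. In cylindrical coordinates $(r,\theta,z)$ its vorticity is $r\xi\,\bfe_\theta$, and the Euler equations say that the \textit{relative vorticity} $\xi$ is transported:
\begin{equation}\label{eq:euler}
\rd_t\xi+\bfu\cdot\nb\xi=0,\qquad \bfu=\calK[\xi]:=\nb\times(-\Delta_{\R^3})^{-1}(r\xi\,\bfe_\theta).
\end{equation}
We call $\int\xi\dd\bfx$ the \textit{mass} (it is $2\pi$ times the circulation) and $\frac12\int r^2\xi\dd\bfx$ the \textit{impulse}. Hill's vortex \cite{Hill} of radius $a$ and center $y\bfe_z$ is
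$$\xi_{a,y}:=\mathbf 1_{\{|\bfx-y\bfe_z|<a\}}.$$
The function $\xi_{a,\,y+W(a)t}$ solves \eqref{eq:euler}. Its speed, mass and impulse are
$$W(a)=\frac{2}{15}a^2,\qquad V(a)=\frac{4\pi}{3}a^3,\qquad P(a)=\frac{4\pi}{15}a^5.$$

Choi \cite{Choi} proved that one Hill's vortex is stable, and Sim \cite{Sim} proved the same for a mirror-symmetric pair moving apart. In the latter case the interaction is small and decays. This paper treats the opposite situation, in which a larger vortex starts behind a smaller one and catches up with it. As for any solitary wave, the basic questions are whether the vortices survive and whether the collision is elastic.

\subsection{Main statement}

Put $\nrm f_*:=\nrm f_{L^1(\R^3)}+\nrm{r^2f}_{L^1(\R^3)}$. All solutions in this paper satisfy $0\le\xi\le1$; see Subsection~\ref{subsec:class}. Given $a_1>\dots>a_N>0$, we call a solution on $\R$ \textit{incoming} with these radii if
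$$\Big\Vert\xi(t)-\sum_{j=1}^N\xi_{a_j,y_j(t)}\Big\Vert_*\to0\quad\mbox{as }t\to-\infty,\qquad\mbox{for some } y_j(t)=W(a_j)t+o(t).$$
Thus the first vortex is the largest and comes from behind.

\begin{thm}[Every collision is inelastic]\label{thm:inelastic}
Let $N\ge2$ and $a_1>\dots>a_N>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There exists an incoming solution with these radii.
\item Every incoming solution sheds a wake:
\begin{equation}\label{eq:wake}
\liminf_{t\to-\infty}\,|t|^3\int_{\{z<y_1(t)-\frac32a_1\}}\xi(t)\dd\bfx\ \ge\ K:=\frac{675\pi}{2}\sum_{j=2}^N\frac{a_1^3a_j^5}{(a_1^2-a_j^2)^4}.
\end{equation}
At every time, the support of $\xi(t)$ is unbounded below in $z$.
\item For every incoming solution and every $c>0$,
$$\limsup_{t\to+\infty}\int_{\{z<ct\}}|\bfu(t)|^2\dd\bfx>0.$$
\end{enumerate}
In particular, as $t\to+\infty$, the velocity $\bfu(t)$ is not asymptotic in $L^2(\R^3)$ to that of a finite sum of Hill's vortices, or of any other finite-energy waves traveling with positive speeds.
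\end{thm}

The second theorem follows nearly equal vortices through all their collisions. No ordering of the radii is assumed. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $\dlt\to0$ and are uniform in time and in the initial data.

\begin{thm}[Rebound of nearly equal vortices]\label{thm:rebound}
For each $N\ge2$ there are $\dlt_0,C>0$ with the following property. Let $0<\dlt<\dlt_0$, and let $\xi$ be a solution on $[0,\infty)$ with
$$\Big\Vert\xi(0)-\sum_{j=1}^N\xi_{b_j^0,y_j}\Big\Vert_*\le\dlt^3,\qquad |b_j^0-1|\le\dlt,\qquad y_{j+1}-y_j\ge\dlt^{-2/3}.$$
Then there are continuous centers $z_j(t)$ and radii $b_j(t)$, with $z_j(0)=y_j+O(\dlt^3)$ and $b_j(0)=b_j^0+O(\dlt^3)$, such that the following hold for all $t\geq0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $z_{j+1}-z_j\ge\dlt^{-2/3}/C$ and $|b_j-1|\le C\dlt$, and
$$\Big\Vert r^2\Big(\xi-\sum_j\xi_{b_j,z_j}\Big)\Big\Vert_{L^1}=o(\dlt),\qquad \Big\Vert\xi-\sum_j\xi_{b_j,z_j}\Big\Vert_{L^1}\le C\dlt\log\frac1\dlt.$$
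\item The motion is governed by
\begin{align*}
z_j(t)&=z_j(0)+\int_0^tW(b_j(s))\dd s+o(\dlt)\,t+o(1),\\
W(b_j(t))&=W(b_j^0)+\frac{8}{375}\int_0^t\sum_{i\ne j}\frac{\sgn(j-i)}{|z_j(s)-z_i(s)|^4}\dd s+O(\dlt^2).
\end{align*}
\item The sum $\sum_jb_j$ is constant up to $O(\dlt^2)$, and $\sum_j(b_j-1)^2+\frac15\sum_{i<j}|z_j-z_i|^{-3}$ is constant up to $o(\dlt^2)$.
\item As $t\to\infty$, all the gaps tend to infinity and each $b_j(t)$ has a limit $b_j^+$, with $b_j^+\le b_{j+1}^++o(\dlt)$. Moreover,
$$\lim_{t\to\infty}\int_{\{z<z_1(t)-2\}}\xi(t)\dd\bfx\ge4\pi(b_1^0-b_1^+)-o(\dlt).$$
\end{enumerate}
\end{thm}

\begin{cor}[Collision of two vortices]\label{cor:two}
For every incoming solution with radii $1+\dlt$ and $1$, the smallest distance between the two centers is
$$\big((2/5)^{1/3}+o(1)\big)\,\dlt^{-2/3}.$$
The final radii are $b_1^+=1+o(\dlt)$ and $b_2^+=1+\dlt+o(\dlt)$. For large times, the mass behind the rear vortex is at least $4\pi\dlt-o(\dlt)$, and so is the volume of irrotational fluid inside the front vortex.
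\end{cor}

\begin{rmk}
With $b_j^0=1$, Theorem~\ref{thm:rebound} shows that a widely spaced row of identical Hill's vortices is stable, in the norm used in \cite{Choi,Sim}, under perturbations with $0\le\xi\le1$. Here there is no difference of speeds to separate the vortices. They are driven apart by the interaction itself.
\end{rmk}

\begin{rmk}
Equation \eqref{eq:euler} is invariant under $(t,z)\mapsto(-t,-z)$. So Theorem~\ref{thm:inelastic} gives solutions that converge in $\nrm\cdot_*$, as $t\to+\infty$, to $N\geq2$ Hill's vortices of distinct radii. It also shows that none of them has compact support. This complements a question on the anti-parallel pair in \cite[Section 1.5.1]{Sim}.
\end{rmk}

\subsection{The class of solutions}\label{subsec:class}

A \textit{solution} on an interval $I$ is an axisymmetric $\xi\in C(I;L^1(\R^3))$, with $0\le\xi\le1$ and locally bounded impulse, that satisfies \eqref{eq:euler} in distributions. Its velocity is bounded, by the inequality of Feng and \v Sver\'ak \cite{FS}:
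\begin{equation}\label{eq:FS}
\nrm{\calK[f]}_{L^\infty}\lesssim\nrm f_{L^\infty}^{1/2}\nrm f_{L^1}^{1/4}\nrm{r^2f}_{L^1}^{1/4}.
\end{equation}
Since $|\nb\times\bfu|\le r$, the velocity is also log-Lipschitz on each cylinder $\{r\le R\}$. By uniqueness for the linear transport equation \cite{DL}, $\xi$ is carried by the volume-preserving flow of $\bfu$. Mass, impulse and kinetic energy are conserved. If $r\xi(0)\in L^\infty$, the global solution of \cite{UY} belongs to this class.

An incoming solution is a vortex patch, because the conserved quantity $\int\xi(1-\xi)\dd\bfx$ tends to zero as $t\to-\infty$.

\subsection{Key ideas}

\subsubsection{Impulse moves forward and mass moves backward}
Two vortices at distance $d$ pass impulse from the rear one to the front one at a rate proportional to $d^{-4}$. The vorticity between them is slow, so relative to the vortices it moves backward. Hence the rearmost vortex loses impulse, while the mass in and behind it cannot decrease. A Hill's vortex with less impulse has less volume, and the surplus should be expelled.

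\subsubsection{Going beyond variational stability}
Let $\mu$ be the size of the perturbation of a vortex, in the norm given by the impulse. Both the surplus mass and, for nearly equal radii, the differences of speed are of order $\mu$. We therefore need the mass and the speed of a vortex with errors $o(\mu)$. Energy estimates do not give this, because their weight degenerates on the axis and on the sphere.

We use two test functions in the transport equation instead. The first is the center of mass, cut off logarithmically around the sphere. It gives the speed (Proposition~\ref{prop:speed}). The second behaves like $z^5\log r$. It detects the flow through the two stagnation points, and its large contributions along the axis have a favorable sign. It shows that, on average in time, a vortex cannot hold more mass than the Hill's vortex of the same impulse (Proposition~\ref{prop:mass}).

\subsection{Related topics}

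\subsubsection{Hill's vortex}
Moffatt and Moore \cite{MoMo} found by linear analysis that a perturbed Hill's vortex either sheds a tail or entrains irrotational fluid. Both effects occur in Corollary~\ref{cor:two}. Filamentation of suitable perturbations was proved by Choi and Jeong \cite{CJ}. Sim \cite{Sim} estimated the speed by following the center of mass, with an error of the order of the perturbation. Proposition~\ref{prop:speed} refines that idea and identifies the first-order term. The five-dimensional formulation we use is due to Ni \cite{Ni}, and Amick and Fraenkel \cite{AF} applied it to Hill's vortex.

\subsubsection{Multi-vortex problems}
In the plane, Choi, Jeong and Yao \cite{CJY} proved stability of two receding Lamb dipoles. Abe, Jeong and Yao \cite{AJY} treated $N$ dipoles with strictly ordered speeds, and our decomposition into slabs follows theirs. Solutions asymptotic to two receding vortex pairs were built in \cite{DPMP}. Strong interactions have been studied for thin leapfrogging rings \cite{DPMW,GHH}, and for mirror-symmetric head-on collisions of Lamb dipoles \cite{Min} and of vortex rings \cite{PJMW}. The rings in \cite{PJMW} also shed a wake. We know of no earlier rigorous result on one Hill's vortex catching up with another.

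\subsubsection{Soliton collisions}
For generalized KdV equations, the repulsion of nearly equal solitons was established by Mizumachi \cite{Miz} and by Martel and Merle \cite{MM1}. The strategy of proving inelasticity from a tail created before the collision is due to Martel and Merle \cite{MM2,MM3}. Our weighted sum of energy deficits is modeled on the monotone functionals of \cite{MMT}, and the compactness construction of incoming solutions follows \cite{Mar}.

\subsection{Open questions}

For radii that are not close, Theorem~\ref{thm:inelastic} does not say what comes out of the collision; the vortices might merge. In Corollary~\ref{cor:two}, we do not know whether the front vortex converges to a steady ring, such as one of Norbury's \cite{Nor}. Finally, we use the bounds $0\le\xi\le1$ throughout, so vortices of different strengths or signs are not covered.

\subsection{Organization of paper}

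Section~\ref{sec:prelim} sets up the decomposition into vortices and states three propositions on their dynamics. From these we derive Theorem~\ref{thm:inelastic} in Section~\ref{sec:inelastic}, and Theorem~\ref{thm:rebound} and its corollary in Section~\ref{sec:rebound}. The propositions are proved in Section~\ref{sec:props}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and five-dimensional formulation}

Implicit constants depend only on $N$, on the reference radii fixed below, and on bounds for the mass and impulse. We regard a function of $(r,z)$ also as a function of $X=(X',z)\in\R^4\times\R$, with $r=|X'|$. Let $m$ be Lebesgue measure on $\R^5$ divided by $2\pi$. Then
$$\int f\dd m=\frac12\int_{\R^3}r^2f\dd\bfx,\qquad\mbox{and we write }\nrm f_m:=\int|f|\dd m.$$
Put
$$\Gamma(X):=\frac1{4\pi|X|^3},\qquad v[f]:=\int\Gamma(\cdot-Y)f(Y)\dd m(Y)=(-\Delta_{\R^5})^{-1}f.$$
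The Stokes stream function of $\xi$ is $r^2v$, where $v=v[\xi]$. Hence
$$u^r=-r\rd_zv,\qquad u^z=2v+r\rd_rv,\qquad E[\xi]:=\frac12\nrm\bfu_{L^2}^2=\int\xi v\dd m=\int|\nb v|^2\dd m.$$
For $|f|\le1$ and any ball $B$ of bounded radius centered on the axis, direct estimates of the kernels give
\begin{equation}\label{eq:pot}
\nrm{v[f]}_\infty\lesssim\nrm f_m^{2/5},\qquad\nrm{\nb v[f]}_\infty\lesssim\nrm f_m^{1/5},\qquad\int_B\big(|\calK[f]|+|\nb v[f]|\big)\dd m\lesssim\nrm f_m.
\end{equation}
For a solution $\xi$ and a bounded Lipschitz function $f(t,X)$, equation \eqref{eq:euler} gives
\begin{equation}\label{eq:weak}
\frac{d}{dt}\int f\xi\dd m=\int(\rd_tf+\calL f)\,\xi\dd m,\qquad\calL f:=r^{-2}\bfu\cdot\nb(r^2f)=\bfu\cdot\nb f-2(\rd_zv)f,
\end{equation}
where $\bfu\cdot\nb=u^r\rd_r+u^z\rd_z$. Note that $\calL v=0$. We also apply \eqref{eq:weak} in each variable of double integrals against $\Gamma(X-Y)$. This is justified by mollifying $\Gamma$, since $\bfu$ and $\rd_zv$ are bounded and $\nb\Gamma$ is locally integrable.

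For the unit Hill's vortex, with $\rho=|X|=|\bfx|$,
\begin{equation}\label{eq:vhat}
\hat v:=v[\xi_{1,0}]-\tfrac12W(1)=\begin{cases}(1-\rho^2)/10,&\rho\le1,\\(\rho^{-3}-1)/15,&\rho\ge1.\end{cases}
\end{equation}
Define $e$ by $e(P(a)):=E[\xi_{a,0}]=\frac2{21}a^2P(a)$. It is convex, $e'(P(a))=W(a)$, and $e''(P(1))=1/(5\pi)$.

\subsection{Variational inequality}

In $\R^5$, impulse is volume and kinetic energy is Newtonian energy. We can therefore use the following quantitative Riesz inequality of Frank and Lieb; see also \cite{FP} for sets.

\begin{thm}[\cite{FL}]\label{thm:FL}
There is $c>0$ such that, for every $f\in L^1(\R^5)$ with $0\le f\le1$ and $\nrm f_m>0$,
$$e(\nrm f_m)-\iint\Gamma(X-Y)f(X)f(Y)\dd m\dd m\ \ge\ c\,\nrm f_m^{-3/5}\inf_B\nrm{f-\mathbf 1_B}_m^2.$$
The infimum is over all balls $B\subset\R^5$ with $m(B)=\nrm f_m$.
\end{thm}

\subsection{Trains of Hill's vortices}

Fix reference radii $a_1,\dots,a_N>0$, not necessarily distinct. Write $W_j,V_j,P_j$ for $W(a_j),V(a_j),P(a_j)$. A solution is an \textit{$\eps$-train} on an interval if its mass is at most $1+\sum_jV_j$, and if at each time there are $y_j$ with
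$$y_{j+1}-y_j\ge\eps^{-1},\qquad\Big\Vert\xi-\sum_j\xi_{a_j,y_j}\Big\Vert_m\le\eps.$$
From now on $\eps$ is small.

Fix a smooth axisymmetric $\beta_j$ that equals $z$ for $|X|\le2a_j$ and vanishes for $|X|\ge3a_j$. The function $y\mapsto\int\beta_j(X-y\bfe_z)\xi\dd m$ is $O(\eps)$ at $y_j$, and its derivative is $-P_j+O(\eps)$ for $|y-y_j|\le a_j$. So it has a unique zero $z_j=y_j+O(\eps)$ there. Since $\xi(t)$ determines $y_j$ up to $O(\eps)$, the implicit function theorem and \eqref{eq:weak} show that $z_j(t)$ is well defined and $C^1$.

Let $d_k:=z_{k+1}-z_k$ and $d:=\min_kd_k$. Let $T_k$ be the slab over the middle third of $[z_k,z_{k+1}]$. Let $\Phi_k(t,z)$ be continuous, equal to $0$ behind $T_k$ and to $1$ ahead of it, and affine in $z$ on $T_k$. With $\Phi_0=1$ and $\Phi_N=0$, set
$$\varphi_j:=\Phi_{j-1}-\Phi_j,\qquad\xi_j:=\varphi_j\xi,\qquad h_j:=\xi_j-\xi_{a_j,z_j},\qquad\xi^\circ:=\sum_j\xi_{a_j,z_j}.$$
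The excess impulse $p_j$, the effective radius $b_j$ and the energy deficit $D_j\geq0$ are defined by
$$\nrm{\xi_j}_m=P_j+p_j=P(b_j),\qquad D_j:=e(P_j+p_j)-E[\xi_j].$$
Finally, put
$$\mu:=\sum_j\big(D_j^{1/2}+|p_j|\big)+d^{-3},\qquad q_j:=\min\big\{1,\,\big||\bfx-z_j\bfe_z|-a_j\big|\big\}.$$

\begin{lem}\label{lem:basic}
An $\eps$-train satisfies $\mu\lesssim\eps^{1/2}$ and
\begin{gather}
\nrm{\xi_j-\xi_{b_j,z_j}}_m\lesssim D_j^{1/2},\label{eq:shape}\\
\nrm{h_j}_m^2+E[h_j]+\int q_j|h_j|\dd m\lesssim\mu^2,\label{eq:coercive}\\
\nrm{h_j}_{L^1(\{|z-z_j|\le4a_j\})}\lesssim\mu\log(1/\mu),\label{eq:L1}\\
|\dot z_j-W_j|\lesssim\mu.\label{eq:rough}
\end{gather}
\end{lem}

\begin{proof}
We have $\nrm{h_j}_m\lesssim\eps$, so $|p_j|+D_j\lesssim\eps$ by \eqref{eq:pot}. Fix $j$ and drop the index. By scaling and translation, assume $a_j=1$ and $z_j=0$ at the time considered.

Theorem~\ref{thm:FL} gives a ball $B'\subset\R^5$ of radius $b$ with $\nrm{\xi_j-\mathbf 1_{B'}}_m\lesssim D^{1/2}$. This ball is close to the unit ball. Since $\xi_j$ is even in $X'$, the center of $B'$ is within $O(D^{1/2})$ of the axis. Its $z$-coordinate is $O(D^{1/2})$, because $\int\beta\xi_j\dd m=0$ and $\beta=z$ on $B'$. This proves \eqref{eq:shape} and $\nrm h_m\lesssim\mu$.

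Since $0\le\xi_j\le1$, the function $h$ has the sign of $\rho-1$, so $\hat vh\le0$. Put $Q:=\int|\hat vh|\dd m\simeq\int q|h|\dd m$. Expanding the energy and using the convexity of $e$,
$$D=e(P+p)-e(P)-Wp+2Q-E[h]\ge2Q-E[h].$$
So \eqref{eq:coercive} follows once we show $E[h]\le Q+C\nrm h_m^2$. Write $h=h'+h''$, where $h'$ is the restriction of $h$ to $\{\frac12<\rho<2\}$. Then $\nrm{h''}_m\lesssim Q$, and so $E[h'']\lesssim\eps^{2/5}Q$ by \eqref{eq:pot}. For $\omega\in\mathbb S^4$, put $H(\omega):=\int|h'(\rho\omega)|\dd\rho$. As $|h|\le1$, we have $H(\omega)^2\lesssim\int|\rho-1||h'(\rho\omega)|\dd\rho$, whence $\nrm H_{L^2}^2\lesssim Q$. Splitting the kernel at $|\omega-\omega'|=\tau$ gives
$$E[h']\lesssim\iint_{\mathbb S^4\times\mathbb S^4}\frac{H(\omega)H(\omega')}{|\omega-\omega'|^3}\lesssim\tau Q+\tau^{-3}\nrm h_m^2.$$
Since $E[h]\le2E[h']+2E[h'']$, it suffices to take $\tau$ small.

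For \eqref{eq:L1}, use $|h|\le\mu^{-1}r^2q|h|+\mathbf 1_{\{r^2q\le\mu\}}$. The first term has integral $O(\mu)$. For the second, note that
\begin{equation}\label{eq:slice}
\big|\{z\in[-4,4]:q(r,z)\le s\}\big|\lesssim\min\{1,s\}\qquad\mbox{for }r\le\tfrac12,\ s>0.
\end{equation}
So the region $r\le\frac12$ contributes $O(\mu\log(1/\mu))$. The region $r\ge\frac12$, where $q\le4\mu$, contributes $O(\mu)$.

Finally, differentiating the relation that defines $z_j$ gives
$$\dot z_j\int(\rd_z\beta)\,\xi\dd m=\int(\calL\beta)\,\xi\dd m.$$
For an exact Hill's vortex, the two integrals are $P$ and $WP$. By \eqref{eq:FS} and \eqref{eq:pot}, they differ from these values by $O(\nrm h_m+d^{-3})$. This is \eqref{eq:rough}.
\end{proof}

Since $\xi-\xi^\circ$ is negative only inside the balls, \eqref{eq:L1} gives
\begin{equation}\label{eq:L1global}
\nrm{\xi-\xi^\circ}_{L^1}\le\nrm\xi_{L^1}-\sum_jV_j+C\mu\log(1/\mu).
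\end{equation}

The velocity of $\xi_{a_j,z_j}$ is at most $W_j/8$ at distance at least $2a_j$ from its center. Applying \eqref{eq:FS} to $\xi-\xi^\circ$, we get
\begin{equation}\label{eq:slow}
|\bfu|\le W_j/4\ \mbox{ on }\{2a_j\le|z-z_j|\le3a_j\},\qquad|\bfu|\le W_1/4\ \mbox{ on }\{z\le z_1-2a_1\}.
\end{equation}
By \eqref{eq:rough}, for $2\le|\lambda|\le3$ the fluid crosses the moving plane $z=z_j+\lambda a_j$ only backward. Therefore
\begin{equation}\label{eq:monotone}
M_{j,\lambda}(t):=\int_{\{z<z_j(t)+\lambda a_j\}}\xi(t)\dd\bfx\quad\mbox{is nondecreasing in $t$ for }2\le|\lambda|\le3.
\end{equation}
We call $M_j:=M_{j,2}-M_{j,-2}$ the mass of the $j$-th vortex.

\subsection{Impulse, speed and mass of a vortex}

The following three propositions hold for every $\eps$-train. They are proved in Section~\ref{sec:props}. Put
$$\calD:=\sum_j\frac j{W_j}D_j,\qquad J:=\sum_{k=1}^{N-1}\int(\rd_z\Phi_k)\,\xi\dd m,\qquad F_j:=\frac3{2\pi}\sum_{i\ne j}\frac{\sgn(j-i)P_iP_j}{|z_j-z_i|^4}.$$

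\begin{prop}[Exchange of impulse]\label{prop:exchange}
The functions $p_j$ and $\calD$ are locally Lipschitz in time, and for almost every $t$,
$$|\dot p_j-F_j|\le C(J+\mu d^{-4}),\qquad\dot\calD+cJ\le C\mu d^{-4}.$$
\end{prop}

\begin{prop}[Speed]\label{prop:speed}
For each $\eta>0$ there is $\mu_\eta>0$ with the following property. If $\mu\le\mu_\eta$ on an interval, then there are locally Lipschitz functions $\zeta_j$ on it such that
$$|\zeta_j-z_j|\le C\mu\log(1/\mu),\qquad|\dot\zeta_j-W(b_j)|\le\eta\mu+Cd^{-3}.$$
The constant $C$ does not depend on $\eta$.
\end{prop}

\begin{prop}[Mass]\label{prop:mass}
For each $\eta>0$ there are $\mu_\eta,C_\eta>0$ with the following property. If $\mu\le\nu$ on $I=[t_1,t_2]$ for a constant $\nu\le\mu_\eta$, then
$$\int_I\Big(M_j-V_j-\frac{3p_j}{a_j^2}\Big)\dd t\le\eta\nu|I|+C_\eta(\nu+\Delta_j)\log^2\frac1\nu,$$
where $\Delta_j:=\sup_{2\le|\lambda|\le3}\big(M_{j,\lambda}(t_2)-M_{j,\lambda}(t_1)\big)$.
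\end{prop}

The factor $3/a^2$ is the derivative $dV/dP$ along the family of Hill's vortices.

\section{Inelasticity: proof of Theorem~\ref{thm:inelastic}}\label{sec:inelastic}

\subsection{Existence and rate of convergence}

Take $a_1>\dots>a_N$ as reference radii. Consider an $\eps$-train on $(t_0,-T]$ with $d\gtrsim|t|$. Here $T$ is large, $t_0\ge-\infty$, and we assume that $\calD$ and all $p_j$ tend to zero as $t\to t_0$. Put $\bar\mu(t):=\sup_{(t_0,t]}\mu$. Integrating Proposition~\ref{prop:exchange},
$$\calD(t)+\int_{t_0}^tJ\lesssim\bar\mu(t)|t|^{-3},\qquad|p_j(t)|\lesssim|t|^{-3}.$$
Hence $\bar\mu\lesssim(\bar\mu|t|^{-3})^{1/2}+|t|^{-3}$, which gives
\begin{equation}\label{eq:rate}
\mu(t)\lesssim|t|^{-3},\qquad\int_{t_0}^tJ\lesssim|t|^{-6}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:inelastic}\textup{(i)}]
Let $\xi^n$ be the global solution with $\xi^n(-n)=\sum_j\xi_{a_j,-W_jn}$. Consider the largest interval $[-n,t^*)\subset[-n,-T)$ on which $\xi^n$ is an $\eps$-train and $|z_j-W_jt|\le1$. There \eqref{eq:rate} holds, so $|z_j-W_jt|\lesssim t^{-2}$ by \eqref{eq:rough}. With \eqref{eq:coercive} and \eqref{eq:L1global}, we obtain
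\begin{equation}\label{eq:approx}
\Big\Vert\xi^n(t)-\sum_j\xi_{a_j,W_jt}\Big\Vert_*\lesssim t^{-2}.
\end{equation}
If $T$ is large, independently of $n$, these bounds strictly improve both assumptions. Thus $t^*=-T$.

The $\xi^n$ have bounded mass, impulse and velocity, so they are equicontinuous in time as distributions. A subsequence converges weak-$*$ in $L^\infty$, for every $t\in\R$, to some $\xi(t)$. The kernels $\Gamma$ and $\nb\Gamma$ are locally integrable and vanish at infinity, so the velocities converge locally uniformly in space. Hence $\xi$ solves \eqref{eq:euler}. It is carried by its flow, so it belongs to $C(\R;L^1)$. It inherits \eqref{eq:approx} by lower semicontinuity.
\end{proof}

\subsection{The wake}

\begin{proof}[Proof of Theorem~\ref{thm:inelastic}\textup{(ii)}]
An incoming solution has mass $\sum_jV_j$. It is an $\eps$-train on some interval $(-\infty,-T]$, and $z_j-y_j\to0$ as $t\to-\infty$. So \eqref{eq:rate} holds with $t_0=-\infty$. By Proposition~\ref{prop:exchange},
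$$p_1(t)=\int_{-\infty}^tF_1+O(t^{-6})=-\frac{1+o(1)}{2\pi|t|^3}\sum_{j\ge2}\frac{P_1P_j}{(W_1-W_j)^4}=-\frac{a_1^2}3\,\frac{K+o(1)}{|t|^3}.$$

Fix $\gamma,\eta>0$. Let $I:=[(1+\gamma)t,t]$ and $\nu:=C|t|^{-3}$, so that $\mu\le\nu$ on $I$. By \eqref{eq:L1global}, $\Delta_1\lesssim\nu\log(1/\nu)$. The last term in Proposition~\ref{prop:mass} is therefore $o(\nu|I|)$ as $t\to-\infty$, and
$$\frac1{|I|}\int_I(V_1-M_1)\dd s\ge\big(K(1+\gamma)^{-3}-C\eta-o(1)\big)|t|^{-3}.$$
The function $M_{1,2}$ is nondecreasing and tends to $V_1$ at $-\infty$. So for $s\in I$, \eqref{eq:monotone} gives
$$M_{1,-2}(t)\ge M_{1,-2}(s)=M_{1,2}(s)-M_1(s)\ge V_1-M_1(s).$$
Average over $s\in I$, and let first $t\to-\infty$ and then $\gamma,\eta\to0$. This proves \eqref{eq:wake}.

In particular, for very negative $t$ there is positive mass in $\{z<z_1(t)-2a_1\}$. By \eqref{eq:slow}, these particles stay behind the plane $z=z_1-2a_1$ until time $-T$, and move with speed at most $W_1/4$. At time $-T$ they satisfy $z\le-\frac34W_1|t|+o(t)$. Thus the support of $\xi(-T)$ is unbounded below. The same holds at every time, because $\bfu$ is bounded.
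\end{proof}

\subsection{The wake retains energy}

Part (iii) follows from part (ii) and the next lemma, which needs no information about the collision itself.

\begin{lem}
Let $\xi$ be a solution on $[0,\infty)$ whose support is unbounded below in $z$. Then for no $c>0$ does $\nrm{\bfu(t)}_{L^2(\{z<ct\})}$ tend to zero as $t\to\infty$.
\end{lem}

\begin{proof}
Suppose that it does. In this proof constants may depend on $c$.

\smallskip\noindent\textbf{[Step 1] The velocity tends to zero uniformly on $\{z\le ct/2\}$.}
On each cylinder $\{r\le R\}$ this follows from the $L^2$ decay and the uniform log-Lipschitz bound. Outside the cylinder, split $\xi$ at $r=R/2$. The outer part has mass $O(R^{-2})$, so its velocity is $O(R^{-1/2})$ by \eqref{eq:FS}. The inner part induces a velocity $O(R^{-3})$ on $\{r\ge R\}$. Now let $R\to\infty$.

\smallskip\noindent\textbf{[Step 2] We have $\nrm{\bfu(t)}_{L^2(\{z<ct/4\})}\lesssim t^{-1}$.}
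The velocity is bounded in $H^1\cap L^\infty$, since $\int r^2\xi^2\dd\bfx\le2\nrm\xi_m$. So the local energy identity holds, with the pressure $\Pi=\sum_{i,k}R_iR_k(u_iu_k)$ given by Riesz transforms. Choose $\chi_0\in C_c^\infty((c/4,c/2))$ with $\int\chi_0^2=1$, and put
$$\chi:=\chi_0(z/t),\qquad\mathcal E(t):=\frac12\int\Big(\int_{z/t}^\infty\chi_0^2\Big)|\bfu|^2\dd\bfx.$$
Then
$$t\,\dot{\mathcal E}=\int\chi^2\Big[\frac12\Big(\frac zt-u^z\Big)|\bfu|^2-\Pi u^z\Big]\dd\bfx.$$
The commutator of $\chi$ with $R_iR_k$ has kernel $O(t^{-1}|\bfx-\bfx'|^{-2})$. By the Hardy--Littlewood--Sobolev inequality and Step 1,
$$\nrm{\chi\Pi}_{L^2}\lesssim\nrm{\chi|\bfu|^2}_{L^2}+t^{-1}\nrm{|\bfu|^2}_{L^{6/5}}\le o(1)\nrm{\chi\bfu}_{L^2}+Ct^{-1}.$$
Hence, for large $t$,
$$t\,\dot{\mathcal E}\ge\frac c{16}\nrm{\chi\bfu}_{L^2}^2-Ct^{-1}\nrm{\chi\bfu}_{L^2}\ge-Ct^{-2}.$$
Since $\mathcal E\to0$, integration over $[t,\infty)$ gives $\mathcal E(t)\lesssim t^{-2}$.

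\smallskip\noindent\textbf{[Step 3] Contradiction.}
Choose $t_1\geq2$ so that $|\bfu|\le c/8$ on $\{z\le ct/2\}$ for $t\ge t_1$. At time $t_1$, some bounded subset of $\{z<0\}$ carries a mass $M>0$. Its particles stay in $\{z<ct/4\}$. By Step 2 and the Cauchy--Schwarz inequality, the mass-weighted integral of their displacement up to time $t$ is $O(\log t)$. So a mass at least $M/2$ lies in the ball of radius $L:=C\log t$ about the origin, where $C$ now depends on this set.

As $\xi\le1$, this mass has impulse at least $cM^2/L$. Let $\psi\geq0$ be a radial cutoff equal to $1$ on that ball and supported in $\{|\bfx|\le2L\}$. For large $t$,
$$\frac{M^2}L\lesssim\int r^2\psi\xi\dd\bfx=\int\bfu\cdot\nb\times(r\psi\,\bfe_\theta)\dd\bfx\lesssim L^{3/2}t^{-1}.$$
This is impossible.
\end{proof}

\section{Rebound: proof of Theorem~\ref{thm:rebound}}\label{sec:rebound}

\subsection{Proof of Theorem~\ref{thm:rebound}}

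Take all the reference radii equal to $1$, and write $W,V,P$ for $W(1),V(1),P(1)$. At $t=0$, the centers $z_j$ and the radii $b_j$ have the stated values, $|p_j|\lesssim\dlt$, and $D_j\lesssim\dlt^3$.

\smallskip\noindent\textbf{[Step 1] Global bounds.}
Fix a small $\eta$. Then fix $\eps\le\eta^4$ so small that Proposition~\ref{prop:speed} applies to every $\eps$-train, and take $\dlt$ much smaller. Consider the largest interval $[0,t^*)$ on which $\xi$ is an $\eps$-train. Define
$$\calH:=\sum_j\frac{p_j^2}{10\pi}+\sum_{i<j}\frac{P^2}{2\pi|\zeta_j-\zeta_i|^3}.$$
For fixed $t<t^*$, put
$$\Lambda^2:=\dlt^2+\sup_{[0,t]}\calH,\qquad\bar\mu:=\sup_{[0,t]}\mu,\qquad A:=\int_0^td^{-4}.$$
On $[0,t]$ we have $|p_j|\lesssim\Lambda\lesssim\eps$ and $d^{-3}\lesssim\Lambda^2$. The forces all transfer impulse forward, in the sense that
$$\sum_jjF_j=\frac{3P^2}{2\pi}\sum_{i<j}\frac{j-i}{|z_j-z_i|^4}\gtrsim d^{-4}.$$
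So Proposition~\ref{prop:exchange} gives
$$\sup_{[0,t]}\calD+\int_0^tJ\lesssim\dlt^2+\bar\mu A,\qquad A\lesssim\Lambda+\int_0^tJ+\bar\mu A.$$
Since $\bar\mu$ is small, $A\lesssim\Lambda$. Then $\bar\mu\lesssim\Lambda+(\bar\mu\Lambda)^{1/2}$, and we conclude that
\begin{equation}\label{eq:Lambda}
\bar\mu+A\lesssim\Lambda,\qquad\int_0^t|\dot p_j-F_j|\lesssim\Lambda^2.
\end{equation}

Let $\tilde F_j:=-\rd\calH/\rd\zeta_j$. This is $F_j$ with the $\zeta_i$ in place of the $z_i$. Thus $\sum_j\tilde F_j=0$ and $|\tilde F_j-F_j|\lesssim\Lambda^{1/2}d^{-4}$. We have
$$\dot\calH=\sum_j\frac{p_j}{5\pi}(\dot p_j-\tilde F_j)-\sum_j\tilde F_j\Big(\dot\zeta_j-W-\frac{p_j}{5\pi}\Big).$$
Also $W(b_j)=W+p_j/(5\pi)+O(p_j^2)$. By \eqref{eq:Lambda} and Proposition~\ref{prop:speed},
\begin{equation}\label{eq:Hvar}
\int_0^t|\dot\calH|\le C(\eta+\Lambda^{1/2})\Lambda^2,
\end{equation}
with $C$ independent of $\eta$. Since $\calH(0)\lesssim\dlt^2$, we get $\Lambda\lesssim\dlt$ if $\eta$ was chosen small enough. So $\xi$ is a $C\dlt^{2/3}$-train on $[0,t^*)$, and $t^*=\infty$ by continuity. For all time,
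$$\mu\lesssim\dlt,\qquad d\gtrsim\dlt^{-2/3}.$$

\smallskip\noindent\textbf{[Step 2] Laws of motion.}
Now that $\mu\lesssim\dlt$ is known, Proposition~\ref{prop:speed} and \eqref{eq:Hvar} apply with any $\eta>0$ once $\dlt$ is small enough. Integrating Proposition~\ref{prop:speed} gives the first law in (ii). The second follows from \eqref{eq:Lambda}, because $\frac1{5\pi}\cdot\frac{3P^2}{2\pi}=\frac8{375}$.

The sum $\sum_jp_j$ is conserved, and $p_j=\frac{4\pi}3(b_j-1)+O(\dlt^2)$. By \eqref{eq:Hvar},
$$\calH=\frac{8\pi}{45}\Big[\sum_j(b_j-1)^2+\frac15\sum_{i<j}|z_j-z_i|^{-3}\Big]+o(\dlt^2)$$
is constant up to $o(\dlt^2)$. This proves (iii).

\smallskip\noindent\textbf{[Step 3] Shape of the vortices.}
Split each $\xi_j$ into its parts inside and outside the ball of radius $2$ about $z_j\bfe_z$. By \eqref{eq:coercive}, the outer part has impulse $O(\dlt^2)$. So by \eqref{eq:pot}, two outer parts have interaction energy $O(\dlt^{14/5})$. Every other pair of parts of $\xi_i$ and $\xi_j$, $i\ne j$, is at distance at least $d/4$. Hence, by Newton's theorem for balls in $\R^5$,
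$$\int\xi_i\,v[\xi_j]\dd m=\frac{P^2}{4\pi|z_j-z_i|^3}+O(\dlt d^{-3}+\dlt^{14/5}).$$
Expanding $E[\xi_j]=e(P+p_j)-D_j$, we find
$$E[\xi]=Ne(P)+W\sum_jp_j+\calH-\sum_jD_j+o(\dlt^2).$$
Conservation of energy and Step 2 give $\sum_jD_j=o(\dlt^2)$ for all time. Part (i) now follows from \eqref{eq:shape} and \eqref{eq:L1global}.

\smallskip\noindent\textbf{[Step 4] The limit $t\to\infty$.}
By \eqref{eq:Lambda}, $d^{-4}$ and $\dot p_j$ are integrable on $[0,\infty)$. So $b_j$ converges, and $d\to\infty$ because $d$ is Lipschitz. As $z_{j+1}>z_j$ for all time, the first law in (ii) forces $b_j^+\le b_{j+1}^++o(\dlt)$.

Apply Proposition~\ref{prop:mass} on $[t,2t]$, with $\nu=C\dlt$ and $\Delta_1\le\nrm\xi_{L^1}$, and let $t\to\infty$. This gives
$$\liminf_{t\to\infty}M_1(t)\le V+4\pi(b_1^+-1)+o(\dlt).$$
On the other hand, \eqref{eq:monotone} gives $M_{1,2}(t)\ge M_{1,2}(0)\ge V(b_1^0)-\dlt^3$. The function $M_{1,-2}=M_{1,2}-M_1$ is nondecreasing, so its limit is at least $4\pi(b_1^0-b_1^+)-o(\dlt)$. This proves (iv).\qed

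\subsection{Proof of Corollary~\ref{cor:two}}

Apply Theorem~\ref{thm:rebound} from a time so negative that its hypotheses hold and $d\ge\dlt^{-1}$ up to that time. By (iii),
$$b_1+b_2=2+\dlt+O(\dlt^2),\qquad(b_1-b_2)^2+\frac2{5d^3}=\dlt^2+o(\dlt^2).$$
With (iv), this determines $b_1^+$ and $b_2^+$ and bounds the wake from below. The second identity bounds $d$ from below by the stated value. That value is attained to leading order when $b_1-b_2$ changes sign.

Finally, by \eqref{eq:monotone}, the mass in $\{z>z_2-2\}$ never exceeds $V+\dlt^3$. For large times the ball of radius $b_2$ has volume $V+4\pi\dlt+o(\dlt)$. Since $\xi$ is a patch, the rest of this ball is irrotational.\qed

\section{Impulse, speed and mass: proof of the propositions}\label{sec:props}

\subsection{Proof of Proposition~\ref{prop:exchange}}

In this proof $o(1)$ refers to $\eps\to0$. Fix $j$, and put $\varphi:=\varphi_j$ and $v_j:=v[\xi_j]$.

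\smallskip\noindent\textbf{[Step 1] Fluxes.}
Writing $\xi=\xi^\circ+(\xi-\xi^\circ)$, we see that
\begin{equation}\label{eq:quiet}
|\bfu(X)|+\int\big(|X-Y|^{-3}+|X-Y|^{-2}\big)\xi(Y)\dd m(Y)=o(1)\qquad\mbox{for }X\in T_k.
\end{equation}
On $T_k$ we have $(\rd_t+\bfu\cdot\nb)\Phi_k=-(c_k-u^z)\rd_z\Phi_k$, where $c_k(t,z)$ lies between $\dot z_k$ and $\dot z_{k+1}$. Put
$$G_k:=\int(c_k-u^z)(\rd_z\Phi_k)\,\xi\dd m,\qquad G_0=G_N=0.$$
By \eqref{eq:rough} and \eqref{eq:quiet}, $G_k\ge0$ and $\sum_kG_k\simeq J$. From \eqref{eq:weak} and \eqref{eq:quiet},
\begin{equation}\label{eq:balance}
\dot p_j=G_j-G_{j-1}+I_1,\qquad\frac d{dt}E[\xi_j]=o(1)J+2I_2,
\end{equation}
where $I_1:=\int\xi_j\,\calL1\dd m$ and $I_2:=\int\xi_j\,\calL v_j\dd m$. Since $\rd_z\Gamma$ is odd and $\calL v=0$, both are commutators:
\begin{align*}
I_1&=\iint\big(\varphi(Y)-\varphi(X)\big)\,\rd_z\Gamma(X-Y)\,\xi(X)\xi(Y)\dd m\dd m,\\
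I_2&=\iint\varphi(X)\big(\varphi(Y)-\varphi(X)\big)\,\calL_X\Gamma(X-Y)\,\xi(X)\xi(Y)\dd m\dd m.
\end{align*}
With a smooth radial cutoff, write $\Gamma=\Gamma^s+\Gamma^l$, where $\Gamma^s$ is supported in $\{|X|\le d/4\}$ and $\Gamma^l$ in $\{|X|\ge d/8\}$.

\smallskip\noindent\textbf{[Step 2] Short range.}
Each $T_k$ has width at least $d/3$, and different $T_k$ are at least $2d/3$ apart. So for $|X-Y|\le d/4$,
$$|\varphi(Y)-\varphi(X)|\le\big(|\rd_z\varphi(X)|+|\rd_z\varphi(Y)|\big)|X-Y|.$$
Since $\bfu$ and $\rd_zv$ are bounded, \eqref{eq:quiet} shows that $\Gamma^s$ contributes $o(1)J$ to $I_1$ and to $I_2$.

\smallskip\noindent\textbf{[Step 3] Long range.}
Let $I_1^l[\xi]$ and $I_2^l[\xi]$ be the contributions of $\Gamma^l$. We claim that, with $\varphi$ and $d$ held fixed,
\begin{equation}\label{eq:lip}
|I_k^l[\xi]-I_k^l[\xi^\circ]|\lesssim d^{-4}\nrm{\xi-\xi^\circ}_m\lesssim\mu d^{-4},\qquad k=1,2.
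\end{equation}
For $k=1$ this holds because $|\nb\Gamma^l|\lesssim d^{-4}$. For $k=2$, define
\begin{align*}
\mathbf A[f](X)&:=\varphi(X)\int\big(\varphi(Y)-\varphi(X)\big)\nb\Gamma^l(X-Y)f(Y)\dd m(Y),\\
B[f](X)&:=\varphi(X)\int\big(\varphi(Y)-\varphi(X)\big)\Gamma^l(X-Y)f(Y)\dd m(Y).
\end{align*}
Then $\nrm{\mathbf A[f]}_\infty+\nrm{\nb B[f]}_\infty\lesssim d^{-4}\nrm f_m$. Using again that $\rd_z\Gamma$ is odd,
$$I_2^l[\xi]=\int\bfu\cdot\mathbf A[\xi]\,\xi\dd m-\iint\big(B[\xi](X)-B[\xi](Y)\big)\rd_z\Gamma(X-Y)\,\xi(X)\xi(Y)\dd m\dd m.$$
The kernel $(B[f](X)-B[f](Y))\rd_z\Gamma(X-Y)$ is bounded by $Cd^{-4}\nrm f_m\Gamma(X-Y)$, and $v[\xi]$ and $v[\xi^\circ]$ are bounded. So the second term satisfies \eqref{eq:lip}. In the first term, replace $\xi$ by $\xi^\circ$ in the last factor and then in $\mathbf A$, using that $\bfu$ is bounded. Finally replace $\bfu$ by $\calK[\xi^\circ]$, using the last bound in \eqref{eq:pot}. This proves \eqref{eq:lip}.

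\smallskip\noindent\textbf{[Step 4] Conclusion.}
For $\xi^\circ$ the short-range terms vanish, because $\varphi$ is constant on each ball. By Newton's theorem in $\R^5$,
$$I_1^l[\xi^\circ]=-2\sum_{i\ne j}P_iP_j\,\rd_z\Gamma\big((z_j-z_i)\bfe_z\big)=F_j.$$
The function $W_j-2v[\xi_{a_j,z_j}]$ vanishes on the boundary of the $j$-th ball, and $\calK[\xi^\circ]$ is divergence free. Therefore
$$W_jI_1^l[\xi^\circ]-2I_2^l[\xi^\circ]=\frac12\int\xi_{a_j,z_j}\,\calK[\xi^\circ]\cdot\nb\Big(r^2\big(W_j-2v[\xi_{a_j,z_j}]\big)\Big)\dd\bfx=0.$$
With \eqref{eq:balance}, the first of these identities proves the estimate for $\dot p_j$. Since $e'(P_j+p_j)=W_j+O(\mu)$, the second gives
$$\dot D_j=W_j(G_j-G_{j-1})+o(1)J+O(\mu d^{-4}).$$
Multiply by $j/W_j$ and sum. As $\sum_jj(G_j-G_{j-1})=-\sum_kG_k\le-cJ$, the estimate for $\dot\calD$ follows.\qed

\subsection{Test functions near one vortex}

Fix $j$. The scaling $\xi(t,\bfx)\mapsto\xi(t/a,a\bfx)$ lets us assume $a_j=1$. We use coordinates centered at $z_j(t)\bfe_z$, and we write $h,p,q,W$ for $h_j,p_j,q_j,W_j$. On $\{|z|\le4\}$ we have $\xi=\xi_{1,0}+h$.

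The velocity in the moving frame is $\bfU+\bfw$. Here, by \eqref{eq:vhat},
\begin{equation}\label{eq:U}
\bfU:=\calK[\xi_{1,0}]-W\bfe_z=2\hat v\,\bfe_z-\tfrac15\min\{1,\rho^{-5}\}\,(r^2\bfe_z-rz\,\bfe_r),
\end{equation}
and $\bfw$ has the stream function $r^2\vartheta$, with
$$\vartheta:=v[h]+v[\xi-\xi_j]-\tfrac12(\dot z_j-W).$$
By \eqref{eq:pot} and Lemma~\ref{lem:basic},
\begin{equation}\label{eq:w}
|\bfw|+|w^r/r|\lesssim\mu^{1/5}\qquad\mbox{on }\{\rho\le4\}.
\end{equation}

Let $\sigma$ be surface measure on $\mathbb S^4$ divided by $2\pi$. For functions of $z$ it is $\pi(1-z^2)\dd z$, and its total mass is $4\pi/3$. For an axisymmetric Lipschitz function $\chi$ supported in $\{\rho\le4\}$, put
$$Y_\chi(t):=\int\chi h\dd\bfx,\qquad g_\chi(z):=\frac d{dz}\chi\big(\sqrt{1-z^2},z\big).$$
Then $\dot Y_\chi=\int(\bfU+\bfw)\cdot\nb\chi\ (\xi_{1,0}+h)\dd\bfx$. The field $\bfU$ is tangent to the unit sphere. The outward flux of $\bfw$ through an upper spherical cap is $2\pi r^2\vartheta$, evaluated on its rim. The divergence theorem and an integration by parts in $z$ therefore give
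\begin{equation}\label{eq:identity}
\dot Y_\chi=\int(\bfU\cdot\nb\chi)\,h\dd\bfx+2\int g_\chi\vartheta\dd\sigma+\int(\bfw\cdot\nb\chi)\,h\dd\bfx.
\end{equation}

Let $\calS g:=\int\Gamma(\cdot-Y)g(Y)\dd\sigma(Y)$ be the single-layer potential. For a spherical harmonic $g$ of degree $l$,
$$\calS g(\rho\omega)=\frac{\min\{\rho^l,\rho^{-l-3}\}}{2l+3}\,g(\omega).$$
On the sphere, $\calS-\frac15$ thus annihilates only the harmonics of degree one. So it is a bijection on the even polynomials in $z$, and also on those with zero $\sigma$-mean.

\begin{lem}\label{lem:linear}
Let $g(z)$ be an even polynomial, and let $f$ be a bounded Lipschitz function that equals $(\calS-\frac15)g$ on $\mathbb S^4$. For each $\eta>0$ there is a test function $\chi$, with $|\chi|\le C_g$, such that for $\mu$ small enough,
$$\Big|\dot Y_\chi-2\int fh\dd m+\big(\dot z_j-W-2v[\xi-\xi_j](0)\big)\int g\dd\sigma\Big|\le\eta\mu.$$
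\end{lem}

\begin{proof}
For small $\tau>0$, define $\kappa(\rho)$ to be $1$ for $|\rho-1|\le\tau^2$, to be $0$ for $|\rho-1|\ge\tau$, and to be $\log(\tau/|\rho-1|)/\log(1/\tau)$ in between. Then
$$\int|\rho-1|\,(\kappa+|\kappa'|)^2\dd\rho\lesssim\frac1{\log(1/\tau)}.$$
Take $\chi:=\kappa(\rho)\int_0^zg$, so that $g_\chi=g$. The field $r^2\bfe_z-rz\,\bfe_r$ is tangent to spheres, so \eqref{eq:U} gives
$$\bfU\cdot\nb\chi=2\hat v\,\rd_z\chi-\tfrac15\min\{1,\rho^{-5}\}\,r^2\kappa g.$$

To estimate the first term, let $A(\rho)$ be the integral of $|h|$ over the sphere of radius $\rho$ in $\R^3$. The part $\{r\le s\}$ of this sphere has area $O(s^2)$. Since $|h|\le1$, it follows that $A(\rho)^2\lesssim\int_{|\bfx|=\rho}r^2|h|$. By the Cauchy--Schwarz inequality and \eqref{eq:coercive},
$$\int|\hat v\,\rd_z\chi\,h|\dd\bfx\le C_g\int|\rho-1|\,(\kappa+|\kappa'|)A\dd\rho\le\frac{C_g\,\mu}{\sqrt{\log(1/\tau)}}.$$
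Fix $\tau$ so that this is at most $\eta\mu/4$. From here on, constants may depend on $\tau$, $g$ and $f$.

We have $\int g\,v[h]\dd\sigma=\int h\,\calS g\dd m$. So the second term of $\bfU\cdot\nb\chi$ and the term $v[h]$ of $\vartheta$ together contribute $2\int\tilde fh\dd m$ to \eqref{eq:identity}, where
$$\tilde f:=\calS g-\tfrac15\min\{1,\rho^{-5}\}\,\kappa g.$$
This function is bounded and Lipschitz, and equals $f$ on the sphere. Thus $|\tilde f-f|\lesssim q$, and replacing $\tilde f$ by $f$ costs $O(\mu^2)$ by \eqref{eq:coercive}.

On the sphere, $v[\xi-\xi_j]$ differs from its value at the origin by $O(d^{-4})=O(\mu^{4/3})$. The last term of \eqref{eq:identity} is $O(\mu^{6/5}\log(1/\mu))$, by \eqref{eq:w} and \eqref{eq:L1}. These errors add up to at most $\eta\mu/2$ when $\mu$ is small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:speed}}

Apply Lemma~\ref{lem:linear} with $g=1$ and $f=\frac13-\frac15=\frac2{15}$. Put $\zeta_j:=z_j+\frac3{4\pi}Y_\chi$. The bound on $\zeta_j-z_j$ follows from \eqref{eq:L1}. Since $\int h\dd m=p$, the lemma gives
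$$\Big|\dot\zeta_j-W-\frac p{5\pi}\Big|\le\frac3{4\pi}\eta\mu+Cd^{-3}.$$
Finally, $W(b_j)=W+p/(5\pi)+O(\mu^2)$.\qed

\subsection{Proof of Proposition~\ref{prop:mass}}

Fix a small $s>0$, and let $\nu$ be much smaller. Let $\Theta(r)\in[0,1]$ be a smooth cutoff, equal to $1$ for $r\le s$ and to $0$ for $r\ge2s$. We estimate separately the two parts of
$$M_j-V_j=\int_{\{|z|\le2\}}(1-\Theta)h\dd\bfx+\int_{\{|z|\le2\}}\Theta h\dd\bfx.$$
Constants $C$ below do not depend on $s$.

\smallskip\noindent\textbf{[Step 1] Away from the axis.}
Put $f_0:=2(1-\Theta)/r^2$. Since $h\ge0$ outside the unit ball, the first part is at most $\int f_0h\dd m$. The $\sigma$-mean of $f_0$ is
$$\bar f_0=\frac32\int_{-1}^1\Big(1-\Theta\big(\sqrt{1-z^2}\big)\Big)\dd z=3+O(s^2).$$
On the sphere, $f_0$ is an even continuous function of $z$. Choose an even polynomial with zero mean that is within $s$ of $f_0-\bar f_0$ on the sphere, and extend it to a bounded Lipschitz function $f$. By \eqref{eq:coercive}, for small $\nu$,
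$$\Big|\int f_0h\dd m-3p-\int fh\dd m\Big|\le Cs\nu.$$
The polynomial $g=(\calS-\frac15)^{-1}f$ has zero mean. So Lemma~\ref{lem:linear} provides a test function $\chi_1$, independent of $\nu$, with
\begin{equation}\label{eq:outer}
\int_{\{|z|\le2\}}(1-\Theta)h\dd\bfx\le3p+\tfrac12\dot Y_{\chi_1}+Cs\nu.
\end{equation}

\smallskip\noindent\textbf{[Step 2] Near the axis.}
Replacing $\Theta$ by $\tilde\Theta:=\Theta\mathbf 1_{\{r>\nu\}}$ changes the second part by $O(\nu^2)$. Define
$$\ell(r):=-\int_r^\infty\tilde\Theta(r')\frac{\dd r'}{r'}\le0,\qquad\chi_2:=k(z)\,\ell(r),$$
where $k$ is smooth, supported in $[-3,3]$, and equal to $5z^5$ on $[-2,2]$. The function $\ell$ vanishes for $r\ge2s$, and $|\ell|\le\min\{\log(1/\nu),2s/r\}$. We bound the three terms of \eqref{eq:identity} from below.

On $\{|z|\le2\}$, \eqref{eq:U} and $z^6=\rho^6+O(r^2)$ give
$$\bfU\cdot\nb\chi_2=\min\{\rho^6,\rho\}\,\tilde\Theta+2k'\ell\,\hat v+O\big(r^2(\Theta+|\ell|)\big).$$
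Both $h$ and $\min\{\rho^6,\rho\}-1$ have the sign of $\rho-1$. Moreover $k'\ge0$, $\ell\le0$ and $\hat vh\le0$. Therefore
$$(\bfU\cdot\nb\chi_2)\,h\ge\tilde\Theta h-Cs\,r|h|\,\mathbf 1_{\{r\le1/2\}}\qquad\mbox{on }\{|z|\le2\}.$$
The last term has integral $O(s\nu)$. This follows from $r|h|\le\nu^{-1}r^2q|h|+r\mathbf 1_{\{rq\le\nu\}}$, together with \eqref{eq:coercive} and \eqref{eq:slice}. The region $2\le|z|\le3$ contributes $O(R\log(1/\nu))$, where
$$R(t):=\int_{\{2\le|z|\le3\}}\xi\dd\bfx.$$

For the boundary term, $|g_{\chi_2}|\lesssim r^{-2}\mathbf 1_{\{r\le2s\}}$, and so $\nrm{g_{\chi_2}}_{L^{8/5}(\sigma)}\lesssim s^{1/2}$. The trace inequality $\dot H^1(\R^5)\to L^{8/3}(\mathbb S^4)$ and Lemma~\ref{lem:basic} give
$$\nrm\vartheta_{L^{8/3}(\sigma)}\lesssim E[h]^{1/2}+d^{-3}+|\dot z_j-W|\lesssim\nu.$$
So this term is $O(s^{1/2}\nu)$.

Finally, $|\bfw\cdot\nb\chi_2|\lesssim|w^r/r|+|\ell||w^z|$. By \eqref{eq:w} and \eqref{eq:L1}, the last term of \eqref{eq:identity} is $O(\nu^{6/5}\log^2(1/\nu))$. Altogether, for small $\nu$,
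\begin{equation}\label{eq:inner}
\int_{\{|z|\le2\}}\Theta h\dd\bfx\le\dot Y_{\chi_2}+Cs^{1/2}\nu+CR\log(1/\nu).
\end{equation}

\smallskip\noindent\textbf{[Step 3] Integration in time.}
By \eqref{eq:L1}, $|Y_{\chi_1}|+|Y_{\chi_2}|\le C_s\nu\log^2(1/\nu)$. By \eqref{eq:rough} and \eqref{eq:slow},
$$\frac d{dt}\int_{2\le|\lambda|\le3}M_{j,\lambda}\dd\lambda=\int_{\{2\le|z|\le3\}}(\dot z_j-u^z)\,\xi\dd\bfx\ge\frac W2R,$$
so $\int_IR\dd t\lesssim\Delta_j$. Add \eqref{eq:outer} and \eqref{eq:inner} and integrate over $I$. Choosing $s$ with $Cs^{1/2}\le\eta$ completes the proof.\qed

\end{document}
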